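\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ca}[1]{\mathcal{#1}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\m}{\mathfrak m}
\newcommand{\dv}{\operatorname{div}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\title{Intersection numbers of $b$-divisors\\ determine a singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The small $b$-Chow ring was introduced by Holmes, Pixton and Schmitt in order to multiply double ramification cycles. We show that the part of this ring supported at a point determines the formal neighbourhood of that point. More precisely, in characteristic zero, a Cohen--Macaulay isolated singularity of dimension at least three is determined by the abelian group of exceptional divisors on all its resolutions, together with the top intersection form. Every isometry of such groups comes, up to sign, from a unique isomorphism of complete local rings. In particular, the Hilbert--Samuel multiplicities of its ideals determine the ring. All of this fails for surfaces.
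\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $(R,\m)$ be the complete local ring of a normal isolated singularity of dimension $d$ in characteristic zero. On a resolution $Y\to\on{Spec}R$, the divisors supported over the closed point form a lattice $\Lambda_Y$, and any $d$ of them have an intersection number. Passing to the colimit over all resolutions gives an abelian group with a symmetric multilinear form,
\begin{equation}\label{eq:form}
\Lambda(R)=\on{colim}_Y\Lambda_Y,\qquad (D_1,\dots,D_d)\mapsto D_1\cdots D_d\in\bb Z .
\end{equation}
This is the degree one part of the small $b$-Chow ring of \cite{HPS}, taken with integer coefficients and with supports in the closed point.

For a complex surface, the form \eqref{eq:form} depends only on the resolution graph, hence only on the topology of the link \cite{Neumann}, and so it does not see moduli. Our purpose is to show that from dimension three onwards it sees everything. By an \emph{isometry} we mean an isomorphism of abelian groups preserving the form. It is not assumed to respect prime divisors, effective divisors or any other structure.

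\begin{theorem}\label{thm:main}
Let $R$ and $R'$ be isolated singularities of dimension $d\ge3$ and of depth at least $3$, over algebraically closed fields of characteristic zero. For every isometry $\varphi\colon\Lambda(R)\to\Lambda(R')$, either $\varphi$ or $-\varphi$ is induced by a unique ring isomorphism $R\to R'$. The second case occurs only for even $d$.
\end{theorem}

The depth condition holds for all Cohen--Macaulay singularities, so for smooth points, complete intersections and rational singularities. Over $\overline{\bb Q}$, the theorem says that the form determines the formal isomorphism class up to Galois conjugation. For a smooth point, it identifies the group of ring automorphisms of $k[[x,y,z]]$ with the full isometry group of an integral cubic form. The theorem also has a consequence which makes no reference to resolutions.

\begin{theorem}\label{thm:mult}
Let $R$ and $R'$ be as above. Let $I\mapsto I'$ be a bijection from the $\m$-primary ideals of $R$ to the $\m'$-primary ideals of $R'$ which preserves products and Hilbert--Samuel multiplicities. Then there is a unique ring isomorphism $\sigma\colon R\to R'$ such that $I'$ and $\sigma(I)$ have the same integral closure for all $I$.
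\end{theorem}

The conjectural formula for the twisted double ramification cycle discussed in \cite{HPS} was proved in \cite{BHPSS}, and the lift of the cycle to blowups was computed in \cite{HMPPS}. We add nothing to those results. Our subject is the ring in which the lift lives. It is generated by divisors \cite{MPS}, and we ask how much the products of these divisors know.

The form \eqref{eq:form} was studied by Boucksom--Favre--Jonsson \cite{BFJ} and Boucksom--de Fernex--Favre \cite{BdFF}, and we borrow from them the use of multiplier ideals to approximate nef $b$-divisors, an idea going back to Demailly. The closest earlier reconstruction statement we know is that of Fantini \cite{Fantini}, who recovers $R$ from its non-archimedean link \emph{together with its sheaf of functions}; the topology of valuation spaces alone is studied in \cite{deFelipe}. Concluding with the fundamental theorem of projective geometry is a familiar step in the reconstruction of fields and varieties \cite{BT}, \cite{KLOS}.

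The proof starts in section \ref{sec:index} with a converse to the Hodge index theorem, which recovers the nef cone from signatures. In section \ref{sec:valuations} we recover the divisorial valuations. In section \ref{sec:harmonic} we give a numerical condition forcing a function on these valuations to come from a divisor on $\on{Spec}R$. This yields the lattice of ideals in section \ref{sec:ideals} and the ring in section \ref{sec:ring}. Section \ref{sec:example} gives counterexamples for surfaces.

\subsection*{Notation and setup}

A \emph{singularity} is the completed local ring $(R,\m)$ at a closed point of a normal variety over an algebraically closed field $k$ of characteristic zero, such that $U=X\setminus\{\m\}$ is regular, where $X=\on{Spec}R$. The ring $R$ itself may be regular. Objects attached to a second singularity $R'$ carry a prime. Outside section \ref{sec:example} we assume $d=\dim R\ge3$.

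A \emph{model} is a regular scheme $Y$ which is the blowup of an $\m$-primary ideal. Its \emph{fibre} is the preimage of $\m$, and its \emph{components} are the irreducible components of the fibre. Models arise by flat base change from blowups of a variety, so resolution of singularities and the usual vanishing theorems apply to them. In particular, starting from any model, those obtained by successively blowing up smooth centres in the fibre are cofinal. A model is \emph{snc} if its reduced fibre has simple normal crossings.

\section{The $b$-divisors over a point}\label{sec:setup}

Write $\Lambda=\Lambda(R)$. An element of $\Lambda$ is \emph{defined on} $Y$ if it lies in $\Lambda_Y$, and it is \emph{nef} if it has non-negative degree on all curves in the fibre. Let $\ca V$ be the set of valuations $v_E=\on{ord}_E$, where $E$ runs over the components of all models. We write $E_v$ for the component corresponding to $v$ on any sufficiently high model.

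Taking coefficients, we view $D\in\Lambda$ as a function $\ca V\to\bb Z$, and we order functions pointwise. Any function $W\colon\ca V\to\bb Z$ has a trace $W_Y=\sum_EW(v_E)E$ on each model. For a non-zero ideal $I$ we put $Z(I)(v)=v(I)$, and similarly for elements; this is opposite to the sign convention of \cite{BFJ}. Thus
\[
Z(IJ)=Z(I)+Z(J),\qquad Z(I+J)=\min(Z(I),Z(J)).
\]
If $I$ is $\m$-primary, then $-Z(I)$ is a nef element of $\Lambda$, and the multiplicity of $I$ is $-(-Z(I))^d$. Each $\Lambda_Y$ contains an ample divisor, so these elements generate $\Lambda$. It follows that $\Lambda$ is closed under $\min$ and $\max$. With $M=Z(\m)$, every $D\in\Lambda$ satisfies $|D|\le cM$ for some $c$. Nef elements are $\le0$ by the negativity lemma. The whole construction depends only on the scheme $X$, so ring isomorphisms induce isometries.

We use two standard facts repeatedly.
\begin{itemize}
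\item[(V)] We have $Z(f)\ge Z(I)$ if and only if $f$ lies in the integral closure $\overline I$. For $\m$-primary $I$ this is seen on a model principalising $I$, and in general $\overline I=\bigcap_N\overline{I+\m^N}$; see \cite[\S6.8]{HS}.
\item[(C)] Chevalley's lemma: if $J_N$ is a decreasing sequence of ideals with intersection $J$, then for each $s$ we have $J_N\subseteq J+\m^s$ for large $N$. In particular, for each $s$ there is an $l$ such that $Z(f)\ge lM$ implies $f\in\m^s$.
\end{itemize}

\section{Index lemma}\label{sec:index}

We call $\beta\in\on{Sym}^{d-2}\Lambda$ \emph{positive} if $\beta\cdot T\ge0$ for every subvariety $T$ of dimension $d-2$ in the fibre of every model on which $\beta$ is defined. Products of nef elements are positive.

\begin{lemma}[Index lemma]\label{lem:index}
The element $\beta$ is positive if and only if the subspaces of $\Lambda_{\bb Q}$ on which $x\mapsto\beta\cdot x^2$ is positive definite have bounded dimension.
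\end{lemma}
\begin{proof}
Let $\beta$ be defined on $Y$. Let $Y_1\to Y$ be the blowup of a smooth subvariety $T$ of the fibre with $\dim T\le d-2$, and let $F$ be the exceptional divisor. By the projection formula, $\Lambda_{Y_1}=\Lambda_Y\oplus\bb ZF$ is an orthogonal decomposition, and
\[
\beta\cdot F^2=\begin{cases}-\beta\cdot T&\text{if }\dim T=d-2,\\0&\text{otherwise.}\end{cases}
\]
So if $\beta$ is positive, the dimensions are bounded by the rank of $\Lambda_Y$.

Suppose instead that $\beta\cdot T<0$. After an embedded resolution $T$ is smooth, and blowing it up adds an orthogonal vector of positive square. The new exceptional divisor contains a subvariety of dimension $d-2$ dominating $T$. The degree of $\beta$ on it is again negative, so we can repeat this indefinitely.
\end{proof}

For $d=3$, positive means nef, so the lemma already describes the nef cone. In higher dimension we need one more step.

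\begin{lemma}\label{lem:cone}
Let $\ca C\subseteq\Lambda$ span $\Lambda_{\bb Q}$, and suppose that every product of $d-2$ elements of $\ca C$ is positive. Then either all elements of $\ca C$ are nef, or all elements of $-\ca C$ are nef.
\end{lemma}
\begin{proof}
We may assume $d\ge4$. We first show that each $v\in\ca V$ has a sign $\epsilon(v)$ such that $\epsilon(v)D$ is nef on $E_v$ for all $D\in\ca C$. If not, there are $D_\pm\in\ca C$ and curves $C_\pm\subset E_v$, on a common model, with $\pm D_\pm\cdot C_\pm>0$. Choose an irreducible surface $S\subset E_v$ containing both curves. After an embedded resolution, and after replacing the $C_\pm$ by curves dominating them, we may assume that $S$ is smooth. Let $F\to S$ be the exceptional divisor of its blowup, a $\bb P^{d-3}$-bundle.

For $\gamma\in\on{Sym}^{d-3}\Lambda$, let $\rho\colon F_1\to S$ be the strict transform of $F$ on a model where $\gamma$ is defined, and let $a(\gamma)$ be the degree of $\gamma$ on the generic fibre of $\rho$. Then $a$ is linear, and $a((-F)^{d-3})=1$. If $\gamma$ is a product of elements of $\ca C$, then
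\[
0\le D_\pm\cdot\gamma\cdot\rho^*C_\pm=a(\gamma)\,(D_\pm\cdot C_\pm),
\]
so $a(\gamma)=0$. Such products span, which is a contradiction.

It remains to show that $\epsilon$ is constant. Otherwise, since fibres are connected, some snc model $Y$ has two components of opposite signs which meet. Let $T_0$ be a component of their intersection. After blowing up $T_0$, the new component meets one of the opposite sign in a copy $T_1$ of $T_0$. Continuing, we obtain $T_n\subset Y_n$ for all $n$. The rings $\ca O_{Y_n,T_n}$ are successive quadratic transforms of a two-dimensional regular local ring, so their union is a valuation ring \cite{Abhyankar}. Hence any given ideal of $R$ becomes principal in $\ca O_{Y_n,T_n}$ for large $n$.

Write an ample $H\in\Lambda_Y$ as a rational combination of finitely many $D_i\in\ca C$. For large $n$, the $D_i$ are defined on a model over $Y_n$ which is isomorphic to $Y_n$ above the generic point of $T_n$. The strict transform of $T_n$ lies on two components of opposite signs. So every $D_i$ is numerically trivial on it, and hence so is $H$. This is impossible, since it maps onto $T_0$, which has positive dimension.
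\end{proof}

Now let $\varphi\colon\Lambda\to\Lambda'$ be an isometry. It preserves positivity by Lemma \ref{lem:index}, so by Lemma \ref{lem:cone} one of $\pm\varphi$ takes nef elements to nef elements. We have $H^d\le0$ for nef $H$, with strict inequality for ample $H$, so for odd $d$ the sign is $+$. For even $d$ the map $-\varphi$ is also an isometry. Applying the same argument to $\varphi^{-1}$, we may and do assume from now on that \emph{$\varphi$ identifies the two nef cones}.

\section{Recovering the valuations}\label{sec:valuations}

\begin{lemma}\label{lem:effective}
An element $D\in\Lambda$ satisfies $D\ge0$ if and only if $D\cdot H_1\cdots H_{d-1}\ge0$ for all nef $H_i\in\Lambda$.
\end{lemma}
\begin{proof}
Necessity is clear. For a cycle $T$ of dimension $j\ge1$ on $X$, write $T\cdot D_1\cdots D_j$ for the intersection number on its strict transform. If $j\ge2$ and $f\in\m$ vanishes on no component of $T$, then for large $N$
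\begin{equation}\label{eq:cut}
\dv_T(f)\cdot D_1\cdots D_{j-1}=-T\cdot Z\big((f)+\m^N\big)\cdot D_1\cdots D_{j-1}.
\end{equation}
Indeed, on the normalised strict transform of a component of $T$, the divisor of $f$ has zero intersection with $D_1\cdots D_{j-1}$, and its part over $\m$ is the trace of $Z((f)+\m^N)$ for large $N$.

Suppose that $D$ satisfies the inequalities but has a negative coefficient on an snc model $Y$ where it is defined. Write $Y$ as the blowup of an ideal $\fr a$. General linear combinations $f_1,\dots,f_{d-2}$ of generators of $\fr a$ cut out a surface $T\subset X$. Its strict transform $\widetilde T\subset Y$ is a general linear section, so it is regular and meets every component transversally. Applying \eqref{eq:cut} $d-2$ times gives $T\cdot D\cdot H\ge0$ for all nef $H$.

The intersection matrix of the fibre of $\widetilde T$ is negative definite, and $D|_{\widetilde T}$ has a negative coefficient. So there is a divisor $B$ supported on this fibre, of positive degree on each of its curves, with $D\cdot B<0$. It is ample, and $-B$ is effective with full support. After replacing $B$ by a multiple, $\fr b=H^0(\widetilde T,\ca O(B))$ generates $\ca O(B)$. This is an ideal of finite colength in $H^0(\widetilde T,\ca O)$, contained in the Jacobson radical. The map $R\to H^0(\widetilde T,\ca O)$ has cokernel of finite length, so some power $\fr b^r$ lies in its image. Let $\fr c\subset R$ be the preimage of $\fr b^r$. Then $H=-Z(\fr c)$ is nef and restricts to $rB$, giving $T\cdot D\cdot H<0$, a contradiction.
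\end{proof}

Thus $\varphi$ is an isomorphism of ordered groups. In particular it preserves $\min$ and $\max$, and $c^{-1}M'\le\varphi(M)\le cM'$ for some $c>0$.

\begin{corollary}\label{cor:valuations}
There is a bijection $v\mapsto v'$ from $\ca V$ to $\ca V'$ with $(\varphi D)(v')=D(v)$ for all $D\in\Lambda$. A nef element $D$ is numerically trivial on $E_v$ if and only if $\varphi D$ is numerically trivial on $E_{v'}$.
\end{corollary}
\begin{proof}
For $\gamma\in\on{Sym}^{d-1}\Lambda$ we have an equality of finite sums
\begin{equation}\label{eq:expand}
\sum_{v\in\ca V}D(v)\,(E_v\cdot\gamma)=D\cdot\gamma=\sum_{w\in\ca V'}(\varphi D)(w)\,(E_w\cdot\varphi\gamma).
\end{equation}
Fix $v$, and take $\gamma=H^{d-1}$ with $H$ ample on a model containing $E_v$. We find $w_1,\dots,w_r\in\ca V'$ and $c>0$ such that $D(v)\le c\sum_j(\varphi D)(w_j)$ for all $D\ge0$.

Suppose that the functional $D\mapsto D(v)$ is not a positive multiple of any of the functionals $D\mapsto(\varphi D)(w_j)$. Choose $D_j$ with $D_j(v)>0\ge(\varphi D_j)(w_j)$. Then $D=\min_j\max(D_j,0)$ violates the inequality. So the first functional is a positive multiple of one of the others, and they are equal because both map onto $\bb Z$. This defines $v'$, and symmetry gives bijectivity.

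Distinct valuations give linearly independent functionals, so \eqref{eq:expand} now shows that $E_v\cdot\gamma=E_{v'}\cdot\varphi\gamma$ for all $\gamma$. A nef $D$ is numerically trivial on $E_v$ exactly when $E_v\cdot D\cdot\beta=0$ for all $\beta\in\on{Sym}^{d-2}\Lambda$, and the last claim follows.
\end{proof}

We use this bijection to extend $\varphi$ to all functions on $\ca V$.

\section{Harmonic $b$-divisors}\label{sec:harmonic}

From now until the end of section \ref{sec:ring}, both singularities have depth at least $3$.

\begin{definition}
A function $W\colon\ca V\to\bb Z$ is \emph{harmonic} if there is an increasing sequence $D_N\in\Lambda$, with each $-D_N$ nef, having the following property: for each $v\in\ca V$ and all sufficiently large $N$, we have $D_N(v)=W(v)$ and $D_N$ is numerically trivial on $E_v$.
\end{definition}

By Corollary \ref{cor:valuations}, $\varphi$ preserves harmonic functions. For $0\ne f\in\m$ the function $Z(f)$ is harmonic. To see this, take $D_N=Z((f)+\m^N)$: once $Nv(\m)>v(f)$, the section $f$ generates $\ca O(-D_N)$ along $E_v$. This section proves a converse.

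\begin{proposition}\label{prop:harmonic}
If $W$ is harmonic, then there are an effective Weil divisor $\Gamma$ on $X$, an integer $n\ge1$ and an element $p\in R$ with $n\Gamma=\dv(p)$ and $nW=Z(p)$.
\end{proposition}

In this situation we write $W=Z(\Gamma)$. By (V) and normality, $Z(\Gamma_1)\ge Z(\Gamma_2)$ if and only if $\Gamma_1\ge\Gamma_2$.

For the proof, fix a harmonic $W$ with its sequence $D_N$, an snc model $Y$, and an ample $H\in\Lambda_Y$. Write $k_Y(v)$ for the coefficient of $E_v$ in the relative canonical divisor over $Y$.

\begin{lemma}\label{lem:multiplier}
There is a constant $c$ such that for every integer $r\ge1$ there exists $0\ne f_r\in R$ with
\[
v(f_r)\ge rW(v)-k_Y(v)\quad\text{for all }v\in\ca V,
\]
and with $v_E(f_r)\le rW(v_E)+c$ for all components $E$ of $Y$.
\end{lemma}
\begin{proof}
Let $A\in\Lambda_Y$ be very ample, and choose a positive multiple $G$ of $A$ such that $G-K_Y-dA$ is ample. Note that $G\le0$. Let $\mu\colon Y_N\to Y$ be a model on which $D_N$ is defined, and put
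\[
\ca F_N=\mu_*\ca O(K_{Y_N/Y}+G-rD_N).
\]
Relative Kawamata--Viehweg vanishing for $Y_N\to Y$ and $Y_N\to X$ gives $H^i(Y,\ca F_N(-iA))=0$ for $0<i<d$. For $i\ge d$ this group vanishes because the fibre has dimension $d-1$. So $\ca F_N$ is globally generated, by Castelnuovo--Mumford regularity; compare \cite[\S9.4]{Lazarsfeld}. Its global sections form the ideal
\[
J_N=\{f\in R: v(f)\ge rD_N(v)-k_Y(v)-G(v)\text{ for all }v\in\ca V\}.
\]
These ideals decrease. By global generation, $v_E(J_N)=rW(v_E)-G(v_E)$ for all components $E$ of $Y$ and all large $N$. By (C) the same equalities hold for $J=\bigcap_NJ_N$. Take for $f_r$ a general linear combination of generators of $J$.
\end{proof}

Next we set up the calculus of infinitely near points in codimension two. A \emph{point of level $0$} is the generic point of a subvariety of dimension $d-2$ in the fibre of $Y$. Its local ring is regular of dimension two. A \emph{point of level $n+1$} is a closed point on the blowup of the local ring of a point of level $n$, which we call its \emph{predecessor}. Each such point $\zeta$ appears on some model, and its order valuation $w_\zeta$ lies in $\ca V$. If $\zeta$ lies over the generic point of $T\subset Y$, we put
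\[
[\zeta]=[k(\zeta):k(T)]\,T,\qquad h_\zeta=[\zeta]\cdot H^{d-2}\in\bb Z_{>0}.
\]
We write $\xi\to E$ if $\xi$ lies on the strict transform of a component $E$ of $Y$, and $\xi\to\zeta$ if it lies on the strict transform of the exceptional curve of $\zeta$. For a function $V$ on $\ca V$ we put
\[
m_\zeta(V)=V(w_\zeta)-\sum_FV(v_F),
\]
where $F$ runs over the one or two components of the fibre passing through $\zeta$. For a divisor $\Gamma$ on $X$, let $m_\zeta(\Gamma)$ be the multiplicity of its strict transform at $\zeta$. Then $m_\zeta(Z(f))=m_\zeta(\dv f)$ and $m_\zeta(k_Y)=1$. Writing $\widetilde\Gamma$ for the strict transform on $Y$, Noether's formula gives
\begin{equation}\label{eq:noether}
\widetilde\Gamma|_E=\sum_{\xi\to E}m_\xi(\Gamma)[\xi],\qquad m_\zeta(\Gamma)h_\zeta=\sum_{\xi\to\zeta}m_\xi(\Gamma)h_\xi .
\end{equation}

\begin{lemma}\label{lem:proximity}
The integers $m_\zeta=m_\zeta(W)$ are non-negative. The set $\Sigma=\{\zeta:m_\zeta>0\}$ is closed under taking predecessors, and
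\begin{equation}\label{eq:proximity}
-W_Y|_E\equiv\sum_{\xi\to E}m_\xi[\xi],\qquad m_\zeta h_\zeta=\sum_{\xi\to\zeta}m_\xi h_\xi ,
\end{equation}
where all sums are finite and $\equiv$ is numerical equivalence on $E$.
\end{lemma}
\begin{proof}
Let $D\in\Lambda$. Over the local ring of a point of level $0$, the divisor $D-D_Y$ is the finite sum of the total transforms of the exceptional curves, with coefficients $m_\zeta(D)$. Hence the restriction of $D$ to the strict transform of $E$ pushes forward to $D_Y|_E+\sum_{\xi\to E}m_\xi(D)[\xi]$, and
\[
E_{w_\zeta}\cdot D\cdot H^{d-2}=-m_\zeta(D)h_\zeta+\sum_{\xi\to\zeta}m_\xi(D)h_\xi .
\]
For $D=D_N$ the left side is at most $0$. By descending induction on the level, the $m_\zeta(D_N)$ are non-negative, and positivity passes to predecessors. Both properties persist in the limit. Moreover, each equation in \eqref{eq:proximity} holds with $D_N$ in place of $W$ for large $N$.

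To pass to the limit, we check that the non-zero terms in each equation stay within a fixed finite set. The points $\xi\to E$ form chains, one starting at each point of level $0$ on $E$. For large $N$ the sum $\sum_{\xi\to E}m_\xi(D_N)h_\xi$ equals a constant $c$. So at most $c$ chains contribute, each only through its first $c$ points. Once the trace of $D_N$ on $Y$ has stabilised, the multiplicities at level $0$ increase with $N$. The set of contributing chains therefore increases, and so stabilises. The same argument applies to the points $\xi\to\zeta$.
\end{proof}

\begin{lemma}\label{lem:numtriv}
There is an effective divisor $\Gamma$ on $X$ with $m_\zeta(\Gamma)=m_\zeta$ for all $\zeta$. The divisor $W_Y+\widetilde\Gamma$ is numerically trivial on the fibre.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:proximity}, $\Sigma$ has finitely many points of level $0$, each of its points is the predecessor of another, and the sum of $m_\zeta h_\zeta$ over the points of level $n$ does not increase with $n$. So above some level, $\Sigma$ is a finite disjoint union of infinite chains. Along each chain $m_\zeta h_\zeta$ does not increase and $h_\zeta$ does not decrease. Hence $h_\zeta$ is eventually constant, and $m_\zeta$ is eventually a constant integer $b\ge1$. By \eqref{eq:proximity}, all sufficiently late points of the chain then lie on only one component of the fibre.

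Let $\zeta_0,\zeta_1,\dots$ be such a tail, and put $w_n=w_{\zeta_n}$. As $n\to\infty$ we have
\[
W(w_n)=bn+O(1),\qquad k_Y(w_n)=n+O(1),\qquad w_n(f_r)=\sum_{i\le n}m_{\zeta_i}(\dv f_r)+O(1).
\]
The multiplicities $m_{\zeta_i}(\dv f_r)$ do not increase with $i$, so by Lemma \ref{lem:multiplier} they are all at least $rb-1$. Taking $r=2$, we find a prime divisor $P$ of $X$ whose strict transforms pass through every $\zeta_n$. By resolution of curves on an excellent surface, any reduced divisor has multiplicity at most one at $\zeta_n$ for large $n$. So $P$ is unique, and for every divisor $\Delta$ on $X$ we have
\begin{equation}\label{eq:order}
m_{\zeta_n}(\Delta)=\on{ord}_P\Delta\quad\text{for large }n.
\end{equation}
In particular $\on{ord}_P(f_r)\ge rb-1$.

Let $\Gamma$ be the smallest effective divisor with $\Gamma\ge bP$ for each of the chains. By \eqref{eq:order} we have $m_\zeta(\Gamma)\ge m_\zeta$ at all points of large level. By descending induction, using \eqref{eq:noether} and \eqref{eq:proximity}, this holds at all points. So $L=W_Y+\widetilde\Gamma$ satisfies
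\[
L|_E\equiv\sum_{\xi\to E}\big(m_\xi(\Gamma)-m_\xi\big)[\xi],
\]
with non-negative coefficients. On the other hand $\dv f_r\ge r\Gamma-\Gamma_{\on{red}}$, and $Z(f_r)_Y-rW_Y$ is bounded independently of $r$. Intersecting the divisor of $f_r$ on $Y$ with $E\cdot H^{d-2}$ gives
\[
0\ge r\,(L\cdot E\cdot H^{d-2})-O(1).
\]
Hence all the coefficients vanish and $L|_E\equiv0$. The non-negative integers $m_\zeta(\Gamma)-m_\zeta$ vanish at level $0$ and satisfy the second equation of \eqref{eq:proximity}, so they vanish at all levels.
\end{proof}

The last ingredient is well known.

\begin{lemma}\label{lem:torsion}
A line bundle $L$ on $Y$ which is numerically trivial on the fibre is torsion.
\end{lemma}
\begin{proof}
The first cohomology of $\ca O_Y$ with supports in the fibre vanishes, by duality and the Grauert--Riemenschneider theorem. So $H^1(Y,\ca O)$ injects into $H^1(U,\ca O)=H^2_\m(R)$, which is zero by the depth assumption.

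Let $Y_{(n)}$ be the thickenings of the fibre. By the theorem on formal functions, for each $n$ there is an $n'$ such that $H^1(\ca O_{Y_{(n')}})\to H^1(\ca O_{Y_{(n)}})$ is zero. In characteristic zero this forces $\on{Pic}^0(Y_{(n')})\to\on{Pic}^0(Y_{(n)})$ to be zero. A numerically trivial bundle on a projective scheme has a power in $\on{Pic}^0$ \cite[\S9.6]{Kleiman}, so $L$ is torsion on each $Y_{(n)}$.

The kernel of restriction from $\on{Pic}(Y_{(n)})$ to the reduced fibre is $H^1(1+\ca N)\cong H^1(\ca N)$, where $\ca N$ is the nilradical. This group is torsion-free, so a single power of $L$ is trivial on every $Y_{(n)}$. By formal functions again, that power has a global section vanishing nowhere on the fibre, and is therefore trivial.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:harmonic}]
The last two lemmas give $n(W_Y+\widetilde\Gamma)=\dv_Y(p)$ for some $n$ and $p$. So $n\Gamma=\dv(p)$ on $X$, and $p\in R$.

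Let $Y_1$ be an snc model obtained from $Y$ by blowing up smooth centres. All but finitely many infinitely near points of $Y$ are also infinitely near points of $Y_1$. Every prime divisor of $X$ passes through an infinite chain of such points, so by \eqref{eq:order} a divisor is determined by its multiplicities at all but finitely many of them. Hence Lemma \ref{lem:numtriv}, applied to $Y_1$, produces the same $\Gamma$. It follows that $nW_{Y_1}-Z(p)_{Y_1}\in\Lambda$ is numerically trivial, and so it is zero by Lemma \ref{lem:effective}. Such $Y_1$ are cofinal, so $nW=Z(p)$.
\end{proof}

\section{Recovering the ideals}\label{sec:ideals}

For $0\ne f\in\m$, Proposition \ref{prop:harmonic} gives an effective $\bb Q$-Cartier divisor $\Gamma_f$ on $X'$ with
\[
\varphi Z(f)=Z(\Gamma_f),
\]
and $\Gamma_{fg}=\Gamma_f+\Gamma_g$. In the same way, each $0\ne g\in\m'$ gives a divisor $\Delta_g$ on $X$.

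Call a pair $h,f\in\m$ \emph{transversal} if $h$ is a prime element and $(h,f)$ is a radical ideal of height two. A \emph{general} element of an ideal is a general $k$-linear combination of fixed generators. We need the following form of the local Bertini theorem, cf.\ \cite{Flenner}.
\begin{itemize}
\item[(B)] Let $f,g\in\m$ with $\dv g$ reduced, and let $u$ be a general element of an $\m$-primary ideal. Then the pair $f+u,g$ is transversal.
\end{itemize}
Indeed, $f$ and the generators span a linear system without base points on $U$. Resolve $X$ and the components of $V(g)$ so that the system becomes free and the closed fibres are snc, and apply the usual Bertini theorem to the strata of these fibres. This shows that $V(f+u)\cap U$ is regular. Since $f+u$ also avoids any given finite set of non-maximal primes, $V(f+u,g)$ has codimension two and is generically reduced. As $R$ has depth at least $3$, the ring $R/(f+u)$ is normal, hence a domain, and $R/(f+u,g)$ has no embedded primes.

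\begin{lemma}\label{lem:transversal}
If $h,f$ is transversal, then $\Gamma_h$ is a prime divisor not contained in $\Gamma_f$, and the scheme $\Gamma_h\cap\Gamma_f\cap U'$ is reduced.
\end{lemma}
\begin{proof}
Suppose $\Gamma_h=A+B$ with $A$ and $B$ effective and non-zero. Choose $a,b\in R'$ with $\dv a\ge A$ and $\dv b\ge B$, such that neither divisor is $\ge\Gamma_h$. Then $\dv h\le\Delta_a+\Delta_b$, although $\dv h$ is bounded by neither summand. This is impossible for a prime divisor. So $\Gamma_h$ is prime, and it is not contained in $\Gamma_f$ because $h\nmid f$.

Write $n\Gamma_h=\dv p_h$ and $n\Gamma_f=\dv p_f$. Let $0\ne g\in R'$ lie in the radical of $(p_h,p_f)$, and write $l\Delta_g=\dv q$. A multiple of $Z(g)$ is at least $\min(Z(\Gamma_h),Z(\Gamma_f))$, so a multiple of $Z(q)$ is at least $Z((h,f))$. By (V), $q$ vanishes on $V(h,f)$. Hence the ideal $I$ of $\Delta_g$ lies in the radical ideal $(h,f)$. Since $\Delta_g$ is Cartier on $U$, we have $q\m^c\subseteq I^l$ for some $c$, and so $lZ(\Delta_g)+cM\ge lZ((h,f))$. Applying $\varphi$ and then (V), we find an integer $c'$ such that
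\[
(tg)^n\in\overline{(p_h,p_f)}\quad\text{for all }t\in(\m')^{c'}.
\]

Now localise at a minimal prime $\fr q$ of $(p_h,p_f)$. It has height two, so $R'_{\fr q}$ is regular and we may take $t\notin\fr q$. If $s_h$ and $s_f$ are local equations of $\Gamma_h$ and $\Gamma_f$, then $g$ is integral over $(s_h,s_f)$. The elements $g$ generate $\fr qR'_{\fr q}$. So the parameter ideal $(s_h,s_f)$ has multiplicity one, and is the maximal ideal. Thus $\Gamma_h\cap\Gamma_f\cap U'$ is a generically reduced local complete intersection, hence reduced.
\end{proof}

\begin{lemma}\label{lem:principal}
If $f$ is prime, then $\Gamma_f$ is principal.
\end{lemma}
\begin{proof}
We first show that $\Gamma_g\sim\Gamma_{g+h}$ for any transversal pair $h,g$. Since $(h,g)=(h,g+h)$, the two divisors meet $\Gamma_h$ in the same set, by (V). By Lemma \ref{lem:transversal} they restrict to the same Cartier divisor on $T=\Gamma_h\cap U'$. So the torsion line bundle $L=\ca O_{U'}(\Gamma_g-\Gamma_{g+h})$ is trivial on $T$.

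Let $r$ be the order of $L$, and let $\widetilde U\to U'$ be the associated connected cyclic cover of degree $r$. It is the punctured spectrum of a complete normal local domain of dimension $d\ge3$. The preimage of $T$ is the zero set of one function, so it is connected by Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}. On the other hand, over $T$ the cover is obtained by extracting an $r$th root of a unit. The ring $H^0(T,\ca O)$ lies between $\ca O(\Gamma_h)$ and its normalisation, so it is complete local with algebraically closed residue field. The unit therefore has an $r$th root, and the cover splits over $T$. Hence $r=1$.

Now choose a prime $g$ not associate to $f$, and a general $u\in\m$. By (B), the pairs $u-g,g$ and $u-fg,fg$ are transversal. So $\Gamma_g\sim\Gamma_u\sim\Gamma_{fg}=\Gamma_f+\Gamma_g$.
\end{proof}

We obtain a bijection $f\mapsto f'$ between the prime elements of $R$ and of $R'$, taken up to units, with $Z(f')=\varphi Z(f)$. It preserves transversality in both directions, by Lemma \ref{lem:transversal} and the depth assumption. Radical ideals are integrally closed, so by (V), for primes $f,g,h$ with $f,g$ transversal we have
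\begin{equation}\label{eq:collinear}
h\in(f,g)\iff h'\in(f',g').
\end{equation}

\begin{proposition}\label{prop:lattice}
There is an isomorphism $\theta$ from the lattice of ideals of $R$ to that of $R'$, with $Z(\theta I)=\varphi Z(I)$ for all $I\ne0$.
\end{proposition}
\begin{proof}
First let $I$ be $\m$-primary, and let $S$ be the set of prime elements of $R'$ corresponding to primes in $I$. By (C), $S$ contains all primes in some power $\fr a$ of $\m'$. By \eqref{eq:collinear}, any prime in the ideal generated by a transversal pair from $S$ is again in $S$.

We claim that if $x\in S$ and $y\in x+\fr a$ is prime, then $y\in S$. Take $u\in\fr a$ general, and put $z=y-x-u\in\fr a$. By (B), the elements $u$, $x+u$ and $z$ are prime, and the ideals $(u,x)$ and $(z,y)=(z,x+u)$ are radical of height two. So first $x+u\in S$, and then $y\in S$.

By (B), each coset $x+\fr a$ with $x\in\m'$ contains primes. Let $\theta(I)$ be the union of those cosets whose primes lie in $S$. It contains $\fr a$, and it is an ideal. To see the latter, let $x,y\in\theta(I)$ and $a\in R'$. Moving $x$ in its coset, we may assume that it is prime. For general $u\in\fr a$, the pair $y+u,x$ is transversal and $ax+y+u$ is prime, so $ax+y\in\theta(I)$.

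The primes in $\theta(I)$ are exactly the elements of $S$. Every $\m$-primary ideal is generated by the primes it contains, since $x=(x+u)-u$, and likewise in $R'$. By symmetry, $\theta$ is therefore an order isomorphism on these ideals, and $Z(\theta I)=\varphi Z(I)$.

For an arbitrary proper ideal $J$ put $\theta(J)=\bigcap_N\theta(J+\m^N)$, and put $\theta(R)=R'$. By (C), the $\m'$-primary ideals containing $\theta(J)$ are exactly the images of the $\m$-primary ideals containing $J$. A proper ideal $J$ is the intersection of the $\m$-primary ideals $I\supseteq J$, and $Z(J)$ is the supremum of the $Z(I)$. The proposition follows.
\end{proof}

\section{Recovering the ring}\label{sec:ring}

We use the fundamental theorem of projective geometry in the form of Ojanguren and Sridharan \cite{OS}. Let $Q$ and $Q'$ be free modules of finite rank at least $3$ over commutative rings $A$ and $A'$. Suppose given a bijection between their free direct summands of rank one which preserves the relation $p_1\subseteq p_2+p_3$ in both directions. Then it is induced by a bijection $Q\to Q'$ which is semilinear for a ring isomorphism $A\to A'$.

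\begin{proposition}\label{prop:hom}
There is a ring homomorphism $\sigma\colon R\to R'$ with $Z(\sigma a)=\varphi Z(a)$ for all $a\ne0$.
\end{proposition}
\begin{proof}
A non-zero finitely generated module over a local ring is cyclic if and only if it has a unique maximal submodule. So $\theta$ preserves principal ideals and cyclic subquotients.

Fix a regular sequence $t_1,t_2,t_3\in\m$. For a triple $\underline n$ of positive integers put $x_i=t_i^{n_i}$ and $I=(x_1,x_2,x_3)$. The module $Q=I/I^2$ is free of rank $3$ over $R/I$, and $\theta$ identifies its lattice of submodules with that of $Q'=\theta(I)/\theta(I^2)$. So $Q'$ is a direct sum of three cyclic modules. Any two of them have a common complement in their sum, coming from $x_i+x_j$, and are therefore isomorphic. Hence $Q'$ is free of rank $3$ over $R'/\fr b_{\underline n}$, where $\fr b_{\underline n}$ is its annihilator. From $\fr b_{\underline n}\,\theta(I)\subseteq\theta(I^2)$ we get
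\begin{equation}\label{eq:small}
Z(\fr b_{\underline n})\ge\varphi Z(I)\ge\min(n_1,n_2,n_3)\,\varphi(M).
\end{equation}
The free summands of rank one are the cyclic submodules not contained in all maximal submodules, so $\theta$ preserves them. By \cite{OS} we obtain a ring isomorphism $\sigma_{\underline n}\colon R/I\to R'/\fr b_{\underline n}$.

This isomorphism can be read off from any two of the $x_i$. By Nakayama's lemma, we can choose generators $x_i'$ and $x_j'$ of $\theta((x_i))$ and $\theta((x_j))$ whose sum generates $\theta((x_i+x_j))$. For $a\in R$ we can likewise write
\[
\theta((x_i+ax_j))=(x_i'+a'x_j').
\]
Semilinearity then gives $\sigma_{\underline n}(a)=a'\bmod\fr b_{\underline n}$. So if $\underline n$ and $\underline l$ differ in only one entry, then $\sigma_{\underline n}$ and $\sigma_{\underline l}$ agree modulo $\fr b_{\underline n}+\fr b_{\underline l}$. Any two triples with large entries are joined by three such steps, through triples with large entries. By \eqref{eq:small} and (C), the $\sigma_{\underline n}$ therefore converge to a ring homomorphism $\sigma\colon R\to R'$ as all $n_i\to\infty$.

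Finally, fix $a\ne0$ and $v\in\ca V$, and take $(i,j)=(1,2)$. The map $\theta$ preserves sums, so it sends $(x_1,ax_2)$ to $(x_1',a'x_2')$. Hence
\[
\min\big(v(x_1),\,v(a)+v(x_2)\big)=\min\big(v(x_1),\,v'(a')+v(x_2)\big).
\]
For $n_1\gg n_2$ this says that $v'(a')=v(a)$. If $n_2$ and $n_3$ are also large, then $v'(\sigma a-a')>v(a)$. So $v'(\sigma a)=v(a)$.
\end{proof}

\begin{lemma}\label{lem:unique}
A ring endomorphism $\tau$ of $R$ with $Z(\tau a)=Z(a)$ for all $a\ne0$ is the identity.
\end{lemma}
\begin{proof}
By (V) and normality, $\tau a=u_aa$ for a unit $u_a$, and $u_{ab}=u_au_b$. If $a,b\in\m$ is a regular sequence, then $(u_a-u_{a+b})a=(u_{a+b}-u_b)b$ implies $u_a\equiv u_b$ modulo $(a,b)$. Given $c\ne0$ and $N$, choose $a,b\in\m^N$ such that $ca,b$ is a regular sequence. Then $u_{ca}\equiv u_b\equiv u_a$ modulo $\m^N$. So $u_c\equiv1$ modulo $\m^N$ for all $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
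The sign was fixed at the end of section \ref{sec:index}. Apply Proposition \ref{prop:hom} to $\varphi$ and to $\varphi^{-1}$. By Lemma \ref{lem:unique} the two homomorphisms are mutually inverse. We have $\varphi Z(I)=Z(\sigma I)$ for all $\m$-primary $I$, so $\sigma$ induces $\varphi$. If another isomorphism $\sigma_1$ induces $\varphi$, then $Z(\sigma_1a)=Z(\sigma a)$ for all $a\ne0$, and Lemma \ref{lem:unique} gives $\sigma_1=\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
If $Z(I)=Z(J)$, then $I$ and $J$ are both reductions of $I+J$, so $I(I+J)^n=J(I+J)^n$ for large $n$. Hence $Z$ identifies $\Lambda(R)$ with the group completion of the semigroup of $\m$-primary ideals, and the bijection induces a group isomorphism $\varphi$. The polynomial functions $D^d$ and $(\varphi D)^d$ agree on this generating semigroup, so they agree everywhere. By polarisation $\varphi$ is an isometry. Since $\varphi(M)>0$, the sign in Theorem \ref{thm:main} is $+$, and the result follows from (V).
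\end{proof}

\section{Failure of reconstruction for surfaces}\label{sec:example}

For an integer $t\ge0$ consider the cone over a smooth plane cubic,
\[
R_t=\overline{\bb Q}[[x,y,z]]/(y^2z-x^3-xz^2-tz^3).
\]
The blowup of the maximal ideal is a model whose fibre is the cubic, with self-intersection $-3$. Every higher model is obtained by blowing up points, and the total transforms of the exceptional curves are orthogonal. So for every $t$ we have
\[
\Lambda(R_t)\cong\langle-3\rangle\oplus\langle-1\rangle^{\oplus\bb N}.
\]
An isomorphism between two of these rings would make the $j$-invariants of the cubics Galois conjugate. These are the distinct rational numbers $6912/(4+27t^2)$, so the rings $R_t$ are pairwise non-isomorphic. The nef cone is not determined either, since changing the sign of any one basis vector is an isometry. By contrast, in dimension three the blowup of a curve records the degree of every divisor on that curve, and this is what Lemma \ref{lem:index} exploits.

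\section{Logarithmic version; remaining cases}\label{sec:log}

Alongside the $b$-Chow ring, \cite{HPS} considers the smaller ring obtained by allowing only logarithmic blowups. The analogue of Theorem \ref{thm:main} for that ring is false in every dimension. Take the cone over a smooth projective hypersurface, blow up the vertex, and use the log structure of the exceptional divisor. This divisor is smooth, so there are no further logarithmic blowups. The resulting lattice has rank one and records only the degree of the hypersurface. The moduli of the singularity are thus carried entirely by the blowups which are not logarithmic.

We have not settled the following cases. The depth assumption is used in Lemma \ref{lem:torsion} and throughout sections \ref{sec:ideals} and \ref{sec:ring}, and we do not know whether normality would suffice. Integer coefficients are used in Lemmas \ref{lem:proximity} and \ref{lem:numtriv}, so we make no claim about isometries of $\Lambda_{\bb Q}$. Finally, the proof relies on resolution and on vanishing theorems, and does not apply in positive or mixed characteristic.

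\end{document}
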